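\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\eps{\epsilon}
\def\HOM{\texttt{HOM}}

\title{A Polynomial Active Set Algorithm for $\ell_1$-regularized Least Squares and Convex Quadratic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Active set methods are a basic tool for $\ell_1$-regularized least squares and convex quadratic programming. They guess which variables vanish at the solution, solve a linear system in the others, and revise the guess. The known bounds on the number of revisions are superpolynomial, or grow polynomially with a condition number, or require a special or randomly perturbed matrix.

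We prove that the classical homotopy active set method becomes polynomial when it is driven by a random continuation scheme, which shifts bounds and costs and never alters the matrix. On every instance with $n$ variables, accuracy $\eps$ is reached after $O(n^{5/2}\log(C/\eps))$ pivots in expectation, where $C$ depends only on the magnitude of the data. An enhanced version, which adds hysteresis to the active set rule, needs $O(n^{3/2}\log(C/\eps))$ pivots.

For rational data, both versions find an exact solution, and hence its active set, with a polynomial expected number of pivots. Nothing is assumed about rank, conditioning, uniqueness or strict complementarity. The results hold for all monotone linear complementarity problems.
\end{abstract}

\section{Introduction}\label{intro}
Sparse approximate solutions of linear systems are commonly computed by solving
\begin{equation}\label{lasso}
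\min_{x\in\R^n}\ f(x)=\frac12\|Ax-b\|^2+\tau\|x\|_1,
\end{equation}
with $A\in\R^{m\times n}$, $0\ne b\in\R^m$ and $\tau>0$. Once we know the zero components of a solution (its \emph{active set}) and the signs of the others, Problem~\eqref{lasso} reduces to a linear system. Active set methods keep an estimate of this set, solve the corresponding reduced system, and use the result to revise the estimate. They include homotopy methods \cite{AR,LARS,OPT}, subspace and second order methods \cite{BCNO,WYGZ}, and the parametric methods of quadratic programming \cite{Best,CPS,qpOASES}.

The basic question about such a method is how often the estimate has to be revised. Polynomial bounds have long been known for interior point methods \cite{KMY}, which do not work with an active set. For active set methods the situation is as follows.

In \cite{DLR}, De Santis, Lucidi and Rinaldi combine an active set estimate with block coordinate descent for Problem~\eqref{lasso}. They show that the estimate is exact near a strictly complementary solution, and they prove a linear rate. The neighborhood and the rate depend on the instance, so the work needed to identify the active set is not bounded. Their paper is the starting point of this one.

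In \cite{MY}, Mairal and Yu show that the homotopy in $\tau$ can have $(3^n+1)/2$ pieces. Exponential examples are also known for the classical complementary pivoting methods \cite{Fathi,Murty} and for Wolfe's method \cite{DHR}.

In \cite{Gartner}, G\"artner gives a randomized scheme with $\exp(O(\sqrt n))$ expected basis changes. Polynomial bounds are known for special classes of matrices (see e.g.\ \cite{FFGL}). The bound in \cite{FKV} is polynomial in a condition measure that can be exponential in the input length.

In \cite{LS,Sharma}, the homotopy for Problem~\eqref{lasso} is shown to be short when $m\ge n$ and $A$ is perturbed by Gaussian noise of size $\sigma$. As in the smoothed analysis of the simplex method \cite{BH,ST}, the bounds grow polynomially with $1/\sigma$. In \cite{BBHK}, the simplex method is analyzed without perturbing the matrix, in terms of the scaling of the instance and of the solver tolerances.

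The closest result is that of Kelner and Spielman \cite{KS}. They obtain a weakly polynomial simplex algorithm for linear programming by applying random right-hand sides and rescaling to an auxiliary boundedness problem.

To our knowledge, no active set method for Problem~\eqref{lasso}, or for convex quadratic programming, has been proved polynomial on every instance. (We leave aside the device of solving the problem by another method and then pivoting to the answer.)

In this work we give two such methods. The first calls the standard homotopy routine on a sequence of problems with randomly shifted bounds and costs, and does only $O(n)$ work between calls. It needs $O(n^{5/2})$ expected pivots per digit of accuracy. The second always moves toward the solution of the current reduced system of the unshifted problem, and revises the estimate by a two-sided ratio test. It needs $O(n^{3/2})$ expected pivots per digit. In both methods a pivot changes at most two indices of the estimate and costs $O(mn)$ operations. The only linear systems solved are the reduced ones, and the expectation is over the random choices of the algorithm.

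Both results rest on one fact. Along a homotopy, the threshold at which a given variable changes status may oscillate exponentially often, but convexity bounds its total variation independently of the matrix. A randomly placed level is therefore crossed only a few times.

Section~\ref{prelim} rewrites the problem in complementarity form. Section~\ref{changes} describes the pivots and bounds their number along one homotopy. Section~\ref{algo} contains the algorithms and the main theorems, and Section~\ref{concl} lists some open questions. The longer proofs are in the appendices.

\section{Notation and Preliminary Results}\label{prelim}
We write $e$ for a vector of ones, and inequalities between vectors are componentwise. A square matrix $H$, not necessarily symmetric, is \emph{monotone} if $u^\top Hu\ge0$ for all $u$. Given $p\ge2$, a monotone $H$ of order $p-1$, a vector $c\in\R^{p-1}$ and $R>0$, we set
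\begin{equation}\label{border}
M=\begin{pmatrix}H&e\\-e^\top&0\end{pmatrix},\qquad q=\begin{pmatrix}c\\R\end{pmatrix},\qquad G=\|c\|_\infty+R\max_{i,j}|H_{ij}|.
\end{equation}
The matrix $M$ is monotone. We study the linear complementarity problem
\begin{equation}\label{lcp}
s=My+q,\qquad y\ge0,\quad s\ge0,\quad y^\top s=0.
\end{equation}
We assume $G>0$, since otherwise $y=0$ is a solution.

A vector $z=(y,s)\in\R^{2p}$ consists of $p$ \emph{pairs} $z_i=(y_i,s_i)$. The two halves of any other vector $d\in\R^{2p}$ are denoted by $d^y$ and $d^s$. We define
\[
\F=\{z: s=My+q\},\quad \cL=\{z:s=My\},\quad Q(z)=y^\top s,\quad [z,z']=y^\top s'+s^\top y'.
\]
Then $Q(z-z')=Q(z)-[z,z']+Q(z')$, and $Q\ge0$ on $\cL$. Consequently
\begin{equation}\label{mono}
[z,z']\le Q(z)+Q(z')\qquad\text{whenever } z-z'\in\cL.
\end{equation}

Problem~\eqref{lasso} corresponds to $p=2n+1$ and
\begin{equation}\label{lassodata}
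\hat A=(A,\,-A),\qquad H=\hat A^\top\hat A,\qquad c=\tau e-\hat A^\top b,\qquad R=\frac{\|b\|^2}{2\tau}.
\end{equation}
Here $y=(u,\lambda)$, $u=(u^+,u^-)$ and $x=u^+-u^-$. The scalar $\lambda$ is the multiplier of the redundant constraint $e^\top u\le R$.

\begin{proposition}\label{gap}
With the data \eqref{lassodata}, every $z\in\F$ with $z\ge0$ satisfies $f(x)-\min f\le Q(z)$.
\end{proposition}
\begin{proof}
Let $x^\star$ be optimal and let $u^\star$ list its positive and negative parts. From $f(x^\star)\le f(0)$ we get $e^\top u^\star\le R$. The convex function $F(u)=\frac12\|\hat Au-b\|^2+\tau e^\top u$ satisfies $F(u)\ge f(x)$ and $F(u^\star)=f(x^\star)$. Moreover $\nabla F(u)=\tilde s-\lambda e$, where $\tilde s=(s_1,\dots,s_{p-1})$. Hence
\[
f(x)-f(x^\star)\le(\tilde s-\lambda e)^\top(u-u^\star)\le\tilde s^\top u+\lambda(R-e^\top u)=Q(z).\qedhere
\]
\end{proof}

Both algorithms use the point $\bar z^0=(\bar y^0,\bar s^0)\in\F$ given by
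\begin{equation}\label{start}
\bar y^0_i=\frac{R}{4(p-1)}\quad(i<p),\qquad \bar y^0_p=4G.
\end{equation}
Since $\|Hu+c\|_\infty\le G$ whenever $\|u\|_1\le R$, we have $\bar s^0_i\in[3G,5G]$ for $i<p$. Also $\bar s^0_p=3R/4$.

\section{Active set changes along a homotopy}\label{changes}
Complementarity requires each pair to lie on the boundary of the nonnegative quadrant. To treat the two algorithms together we allow slightly more general curves.

\begin{definition}
A \emph{staircase} is a curve in the $(y_i,s_i)$-plane, unbounded at both ends, along which $y_i$ is nondecreasing and $s_i$ is nonincreasing, and which consists of alternately vertical and horizontal \emph{pieces}. Consecutive pieces meet at \emph{corners}, and a bounded set contains finitely many corners.
\end{definition}

Any two points of a staircase satisfy
\begin{equation}\label{anti}
(y_i-y_i')(s_i-s_i')\le0.
\end{equation}
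Given staircases $\Gamma_1,\dots,\Gamma_p$, we consider the parametric problem
\begin{equation}\label{param}
s=My+q^0+tq^1,\qquad z_i\in\Gamma_i\quad(i=1,\dots,p),\qquad t\in[t_0,t_1].
\end{equation}

\begin{definition}
A value $t$ is \emph{critical for $i$} if some solution of \eqref{param} at $t$ has $z_i$ at a corner. It is \emph{critical} if it is critical for some $i$. Problem~\eqref{param} is \emph{regular} if its solutions $(t,z)$ form a bounded set, no solution has two pairs at corners, and $t_0,t_1$ are not critical.
\end{definition}

Regularity will not be an assumption on the data. It will hold with probability one because of the random choices of the algorithms.

\subsection{Local description of the pivots}\label{local}
We recall the parametric principal pivoting method (see \cite[Section 4.5]{CPS}, and \cite{Katz} for piecewise linear curves).

A \emph{state} selects one piece of each staircase. The indices with a vertical piece form the active set estimate $\cA$, and the others form the non-active set $\cN$. We require $M_{\cN\cN}$ to be nonsingular, and we allow $\cN=\emptyset$. A state fixes the values of $y_\cA$ and $s_\cN$, and the reduced system with matrix $M_{\cN\cN}$ determines the other coordinates. Let $\zeta_i$ be the fixed coordinate of pair $i$ and $\eta_i$ the free one. Then
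\begin{equation}\label{tableau}
\eta=T\zeta+\eta^0+t\eta^1,
\end{equation}
where the tableau $T$ is monotone because $Q\ge0$ on $\cL$. The state is \emph{valid} at $t$ if every pair lies on its selected piece.

Starting from a state valid at $t_0$, the method increases $t$ until some pair $i$ reaches a corner. This is a ratio test. It then performs a \emph{pivot}:
\begin{itemize}
\item[-] If $T_{ii}>0$, pair $i$ passes to its next piece.
\item[-] If $T_{ii}=0$, pair $i$ passes to its next piece and $\zeta_i$ is moved along it, with $t$ and the rest of $\zeta$ fixed, until some pair $j$ reaches a corner. Pair $j$ then passes to its next piece. The case $j=i$ is allowed.
\end{itemize}

\begin{proposition}\label{pivots}
Suppose that \eqref{param} is regular and has finitely many critical values. From any state valid at $t_0$, the method reaches a state valid at $t_1$, with at most one pivot for each critical value.
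\end{proposition}
\begin{proof} This is proved in Appendix~\ref{appA}. \end{proof}

A pivot costs $O(p^2)$ operations. With the data \eqref{lassodata}, $M$ has rank at most $m+2$, so $|\cN|\le m+2$. A pivot then costs $O(mn)$ operations if $M_{\cN\cN}^{-1}$ is kept up to date.

\subsection{A global bound on the number of pivots}\label{global}
The next lemma is the source of all our bounds. In its applications $t$ is the homotopy parameter and $\alpha$ is the position of one corner.

\begin{lemma}\label{count}
Let $g\in\R^{2p}$ and $w,\Pi>0$, with $|Q(g)|\le\Pi$. Let $\mathcal K$ be a set of triples $(t,\alpha,W)\in[0,1]\times\R\times\R^{2p}$. Suppose that all members $(t,\alpha,W)$ and $(t',\alpha',W')$ satisfy
\begin{itemize}
\item[a)] $(W-W')-(t-t')g\in\cL$;
\item[b)] $Q(W-W')\le-w(\alpha-\alpha')^2$;
\item[c)] $|[g,W]|\le\Pi$.
\end{itemize}
Let $\nu(\alpha)$ be the number of values $t$ such that $(t,\alpha,W)\in\mathcal K$ for some $W$. If $\nu$ is measurable, then
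\[
\int_\R\nu(\alpha)\,d\alpha\le\sqrt{3\Pi/w}.
\]
\end{lemma}
\begin{proof} This is proved in Appendix~\ref{appA}. \end{proof}

For a \emph{shift} $\ell\in\R^{2p}$, we define the shifted problem
\begin{equation}\label{shifted}
z\in\F,\qquad z\ge\ell,\qquad Q(z-\ell)=0.
\end{equation}
In the variable $Z=z-\ell$, this is Problem~\eqref{lcp} with $q$ replaced by $q+M\ell^y-\ell^s$. For Problem~\eqref{lasso}, the shift changes $b$, the radius $R$ and the weights of the individual terms of the penalty, and it leaves $A$ as it is.

We denote by $\HOM(\ell^0,\ell^1)$ the method of Section~\ref{local}, applied in the variable $Z$ to the shifts $(1-t)\ell^0+t\ell^1$, $t\in[0,1]$. Every $\Gamma_i$ is here the boundary of the quadrant, so $\HOM$ is the usual homotopy routine: a variable is fixed when it reaches its bound and released when its multiplier reaches zero.

\begin{theorem}\label{onehom}
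Fix $\hat z^0,\hat z^1\in\F$, a vector $a\in\R^{2p}$ with $a>0$, and $\theta\in(0,1)$. Let $\ell^j=\hat z^j-d^j$ for $j=0,1$. Suppose that the $4p$ coordinates of $(d^0,d^1)$ are independent, and that each $d^j_l$ is uniform on a subinterval of $[\theta a_l,a_l]$ of length at least $\theta a_l$. Then the problem followed by $\HOM(\ell^0,\ell^1)$ is regular with probability one, and its expected number of critical values is at most
\[
12\,\theta^{-3/2}\sum_{i=1}^p\sqrt{\frac{Q(a)}{a_i^ya_i^s}}.
\]
\end{theorem}
\begin{proof} This is proved in Appendix~\ref{appA}. \end{proof}

\subsection{Comparison with other perturbation strategies}
The bound of Theorem~\ref{onehom} involves neither $M$ nor $q$. For fixed $\theta$ it is $O(p^{3/2})$ as soon as each product $a_i^ya_i^s$ is at least a constant fraction of the average product, however small the perturbation is. This allows us to drive the perturbation to zero at a geometric rate. The bounds in \cite{BH,LS,Sharma,ST} deteriorate polynomially as the noise decreases, and so cannot be used in this way.

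The idea of perturbing right-hand sides and adapting the scale of the perturbation comes from \cite{KS}. The analysis there counts the edges of a planar shadow of a polytope, whereas ours uses only monotonicity. Conditioning on all but one variable and counting level crossings is also the approach of \cite{Sharma}, for Gaussian matrices. Lemma~\ref{count} combines a parametric form of Minty's observation that monotone graphs become Lipschitz after a rotation \cite{Minty} with Banach's indicatrix argument \cite{Banach}. It is related to the fact that monotone maps have locally bounded variation \cite{AA}.

\section{A Polynomial Active Set Algorithm}\label{algo}
We now describe the Random Continuation Active Set Algorithm (\texttt{RC-ASA}). It keeps a running average $\bar z=(\bar y,\bar s)$ of the solutions found so far and a continuation parameter $\rho$. These two quantities set the scale of the next shift. Let
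\begin{equation}\label{vr}
v_i=\sqrt{\bar y_i\bar s_i},\qquad r_i=v_i-\rho,\qquad\delta_i=r_i/v_i.
\end{equation}
We denote by $\cD(\bar z,\rho)$ the distribution of
\begin{equation}\label{dist}
\ell=\bar z-d,\qquad d_i^y=\xi_i\delta_i\bar y_i,\qquad d_i^s=\xi_i'\delta_i\bar s_i,
\end{equation}
where all $\xi_i,\xi'_i$ are independent and uniform on $[0.9,1]$. For $\xi_i=\xi_i'=1$, the pair $\ell_i$ is the positive multiple of $\bar z_i$ whose two coordinates have product $\rho^2$. Throughout this section $0<\eps\le GR$.

\begin{algorithm}[ht]
\caption{\texttt{Random Continuation Active Set Algorithm (RC-ASA)}}
\begin{tabbing}
\hspace{0.7cm}\=\hspace{0.6cm}\=\kill
1\>\textbf{Set} $\bar z^0$ by \eqref{start}, $\rho_0=\sqrt{GR/(2(p-1))}$, $\beta=1/(600p)$, $K=\lceil1800\,p\ln(16GR/\eps)\rceil$.\\
2\>\textbf{Draw} $\tilde\ell^{-1}$ uniformly from the box $[0.9\,\bar y^0,0.95\,\bar y^0]\times[0,0.5\,\bar s^0]$. \textbf{Set} $\cN=\emptyset$.\\
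3\>\textbf{For} $k=0,\dots,K-1$\\
4\>\>\textbf{Draw} $\ell^k$ from $\cD(\bar z^k,\rho_k)$. \textbf{Run} $\HOM(\tilde\ell^{k-1},\ell^k)$ and let $z^k$ be its final solution.\\
5\>\>\textbf{Draw} $\tilde\ell^k$ from $\cD(\bar z^k,\rho_k)$. \textbf{Run} $\HOM(\ell^k,\tilde\ell^k)$.\\
6\>\>\textbf{Set} $\bar z^{k+1}=(1-\beta)\bar z^k+\beta z^k$ and $\rho_{k+1}=(1-\beta/6)\rho_k$.\\
7\>\textbf{End For}\\
8\>\textbf{Return} $\bar z^K$.
\end{tabbing}
\end{algorithm}

Each call of $\HOM$ starts from the state in which the previous call ended. Step~5 makes the next call start from a shift that has not influenced $\bar z^{k+1}$.

The analysis needs Theorem~\ref{onehom} and one more ingredient: the products $\bar y_i\bar s_i$ stay balanced while they decrease. We express this by the conditions
\begin{equation}\label{inv}
\bar z\in\F,\qquad\bar z>0,\qquad\min_i r_i\ge\rho/6,\qquad\|r\|\le3\sqrt p\,\rho,
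\end{equation}
which are modeled on the neighborhoods of the central path used in interior point theory \cite{KMY}.

\begin{proposition}\label{invariant}
Let $(\bar z,\rho)$ satisfy \eqref{inv}, let $\ell$ be in the support of $\cD(\bar z,\rho)$, and let $z$ be any solution of \eqref{shifted}. Then $\bar z^+=(1-\beta)\bar z+\beta z$ and $\rho^+=(1-\beta/6)\rho$ satisfy \eqref{inv}, and $0.99\,\bar z\le\bar z^+\le1.1\,\bar z$.
\end{proposition}
\begin{proof} This is proved in Appendix~\ref{appB}. \end{proof}

\begin{theorem}\label{main}
On every instance of Problem~\eqref{lcp}, \texttt{RC-ASA} terminates with probability one and returns $z\in\F$ with $z\ge0$ and $Q(z)\le\eps$. Its expected number of pivots is
\[
O\Big(p^{5/2}\log\frac{16GR}{\eps}\Big),
\]
with an absolute implied constant.
\end{theorem}
\begin{proof} This is proved in Appendix~\ref{appB}. \end{proof}

For Problem~\eqref{lasso} we have $p=2n+1$, $R=\|b\|^2/(2\tau)$ and $G=\tau+\|A^\top b\|_\infty+R\max_j\|A_j\|^2$, where $A_j$ is the $j$-th column of $A$. By Proposition~\ref{gap}, the output satisfies $f(x)-\min f\le\eps$.

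\subsection{Enhanced version}
The factor $p$ spent on averaging can be saved by placing all the random thresholds in advance. Set
\[
\omega_i=\frac{GR}{2(p-1)}\quad(i<p),\qquad\omega_p=GR.
\]
Given $y_i^0>0$, let $\Gamma_i$ be the staircase that runs between the hyperbolas $y_is_i=\omega_i$ and $y_is_i=10\,\omega_i$, with corners
\begin{equation}\label{stairs}
\Big(10^ky_i^0,\ \frac{w}{10^ky_i^0}\Big),\qquad k\in\mathbb Z,\quad w\in\{\omega_i,10\,\omega_i\}.
\end{equation}

\begin{algorithm}[ht]
\caption{\texttt{Enhanced version (RC-ASA-E)}}
\begin{tabbing}
\hspace{0.7cm}\=\kill
1\>\textbf{Draw} $y^0$ uniformly from the box $[\bar y^0,2\bar y^0]$. \textbf{Set} $K=\lceil\log_4(15GR/\eps)\rceil$.\\
2\>\textbf{Select} for each $i$ the vertical piece $y_i=y_i^0$ of the staircase \eqref{stairs}, so that $\cN=\emptyset$.\\
3\>\textbf{Follow} $s=My+tq$, $z_i\in\Gamma_i$, from $t=1$ to $t=2^K$ by the pivots of Section~\ref{local}.\\
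4\>\textbf{Return} $z/2^K$.
\end{tabbing}
\end{algorithm}

The method has a simple description in terms of the iterate $\hat z=z/t\in\F$. Let $z^{\cN}$ be the solution of the reduced system of the original problem, that is, the point of $\F$ with $y_\cA=0$ and $s_\cN=0$. Between pivots $dz/dt=z^{\cN}$, so $\hat z$ moves on a straight line toward $z^{\cN}$. This is the direction used by active set Newton methods \cite{FJS}. Index $i$ changes side when $t^2\hat y_i\hat s_i$ reaches either end of $[\omega_i,10\,\omega_i]$. As in \cite{DLR}, a variable can be estimated active while it is still nonzero.

\begin{theorem}\label{enh}
On every instance of Problem~\eqref{lcp}, \texttt{RC-ASA-E} terminates with probability one and returns $z\in\F$ with $z\ge0$ and $Q(z)\le\eps$. Its expected number of pivots is at most
\[
40\,p^{3/2}\Big\lceil\log_4\frac{15GR}{\eps}\Big\rceil.
\]
\end{theorem}
\begin{proof} This is proved in Appendix~\ref{appC}. \end{proof}

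\subsection{Exact solutions}
A standard rounding step, as in \cite{KMY}, turns these bounds into bounds for exact solution.

\begin{theorem}\label{exact}
Let $(M,q)$ be rational, with binary encoding length $L$. For a suitable $\eps$, \texttt{RC-ASA} and \texttt{RC-ASA-E}, followed by at most $p$ further ratio tests, solve Problem~\eqref{lcp} exactly. Their expected numbers of pivots are $O(p^{5/2}L)$ and $O(p^{3/2}L)$, respectively. In particular, with a polynomial expected number of pivots, each of them
\begin{itemize}
\item[a)] finds an optimal solution of any rational instance of Problem~\eqref{lasso}, and hence its active set;
\item[b)] solves any rational monotone linear complementarity problem, convex quadratic program or linear program, or determines that it has no solution.
\end{itemize}
\end{theorem}
\begin{proof} This is proved in Appendix~\ref{appC}. \end{proof}

\subsection{Comments on the results}
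We count pivots and arithmetic operations, in exact arithmetic and with exact uniform samples. The bounds are weakly polynomial. We have not optimized the constants or run numerical experiments, and we do not claim a better running time than interior point methods.

The two versions serve different purposes. \texttt{RC-ASA} shows that the unmodified homotopy routine is polynomial under a suitable continuation. \texttt{RC-ASA-E} has the better bound but is less classical. It also switches an index when the product becomes too large, and its staircases can be read as a piecewise linear approximation of the logarithmic barrier.

Neither version is required to decrease the objective at each pivot, and neither walks on the faces of the original feasible set. Thus Theorem~\ref{exact} does not give a polynomial pivot rule for the primal simplex method, or a bound on the diameter of polyhedra.

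\section{Conclusions}\label{concl}
We have shown that the optimal active set of an $\ell_1$-regularized least squares problem, and more generally the solution of a monotone linear complementarity problem, can be found with a polynomial expected number of active set changes. The matrix is arbitrary and is never perturbed.

We leave open whether the randomization can be removed, whether the dependence on $L$ can be removed, and whether a similar bound holds for a natural rule whose iterates are sparse and decrease $f$, as those of \cite{DLR} do.

\appendix
\section{Results related to the number of active set changes}\label{appA}

\begin{proof}[Proof of Proposition~\ref{pivots}]
At $t_0$ every pair is in the relative interior of its piece. Suppose that pair $i$ reaches a corner at the value $t$, which is then critical. By regularity all other pairs are in the relative interiors of their pieces. The coordinate $\eta_i$ arrives in the direction $\sigma=\operatorname{sign}\eta_i^1\ne0$. On the next piece, $\eta_i$ is constant and $\zeta_i$ leaves the corner in the direction $-\sigma$.

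If $T_{ii}>0$, row $i$ of \eqref{tableau} can be solved for $\zeta_i$, so the new selection is a state. In it $d\zeta_i/dt=-\eta_i^1/T_{ii}$, which has the sign $-\sigma$.

If $T_{ii}=0$, monotonicity of $T$ gives $T_{ij}=-T_{ji}$ for all $j$. Moving $\zeta_i$ in the direction $-\sigma$ leaves $\eta_i$ fixed and changes $\eta_j$ at the rate $-\sigma T_{ji}$. The points visited solve \eqref{param} at $t$. By regularity, the move stops after a positive finite distance, with exactly one pair $j$ at a corner. There are two cases.
\begin{itemize}
\item[a)] $j=i$. The set $\cN$ is the same as before the pivot, and only the value of $\zeta_i$ has changed. The new piece leaves its corner in the direction $\sigma$ of the coordinate $\eta_i$, which is the sign of $d\eta_i/dt$.
\item[b)] $j\ne i$. Then $T_{ji}\ne0$, and $\eta_j$ arrives in the direction $\sigma_j=-\sigma\operatorname{sign}T_{ji}$. The principal block of $T$ on $\{i,j\}$ has determinant $T_{ij}^2>0$, so the new selection is a state. Row $i$ of \eqref{tableau} gives $d\zeta_j/dt=-\eta_i^1/T_{ij}$, which has the required sign $-\sigma_j$.
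\end{itemize}
In all cases, the only pair at a corner enters its new piece when $t$ increases. Hence all pairs are in the relative interiors of their pieces for slightly larger $t$, and successive pivots occur at strictly increasing critical values.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
To each member of $\mathcal K$ we attach the number $\pi=tQ(g)-[g,W]$. By c), these numbers lie in an interval of length $3\Pi$. For two members, a) gives
\[
0\le Q\big((W-W')-(t-t')g\big)=Q(W-W')+(t-t')(\pi-\pi').
\]
Together with b), this yields
\begin{equation}\label{key}
w(\alpha-\alpha')^2\le(t-t')(\pi-\pi').
\end{equation}
In particular, $t<t'$ implies $\pi\le\pi'$.

Partition $[0,1]$ into $k$ disjoint intervals of length $1/k$. For each interval $J$, consider the members with $t\in J$, and discard $J$ if there are none. Let $C_J$ be the smallest closed interval containing their values of $\alpha$, and let $o_J$ be the diameter of their set of values of $\pi$. Since $\pi$ is ordered like $t$, we have $\sum_Jo_J\le3\Pi$. By \eqref{key}, $|C_J|\le\sqrt{o_J/(kw)}$. The Cauchy--Schwarz inequality gives
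\[
\int_\R\sum_J\mathbf 1_{C_J}(\alpha)\,d\alpha=\sum_J|C_J|\le\sqrt{3\Pi/w}.
\]
Finitely many distinct values of $t$ lie in distinct intervals once $k$ is large. Hence $\nu(\alpha)\le\liminf_k\sum_J\mathbf 1_{C_J}(\alpha)$, and Fatou's lemma completes the proof.
\end{proof}

The counting functions to which we apply the lemma are measurable. Indeed, they count the points in the fibers of countable unions of semialgebraic sets (in Appendix~\ref{appC}, after the substitution $\alpha\mapsto\exp\alpha$).

\begin{proof}[Proof of Theorem~\ref{onehom}]
Put $g=d^1-d^0$ and $d(t)=d^0+tg$. Then $\theta a\le d(t)\le a$ and $-a\le g\le a$. The solutions at $t$ are the vectors $Z=(Y,S)$ with
\begin{equation}\label{slack}
Z\ge0,\qquad Q(Z)=0,\qquad Z-d(t)\in\cL.
\end{equation}
By \eqref{mono}, they satisfy $[Z,d(t)]\le Q(d(t))$. Therefore
\begin{equation}\label{l1}
[Z,a]\le Q(a)/\theta.
\end{equation}

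\emph{Regularity.} Boundedness follows from \eqref{l1}. Let $\chi(t)=d^s(t)-Md^y(t)$, so that $\chi(t)=S-MY$ for every solution. The endpoints $\chi(0)$ and $\chi(1)$ are independent and have densities on $\R^p$. If a solution has two pairs equal to $(0,0)$, then $\chi(t)$ lies in the span of $p-2$ columns of $(I,-M)$. In that case $\chi(0)$ and $\chi(1)$ are linearly dependent modulo one of finitely many fixed subspaces of codimension at least two, which has probability zero. Similarly, $0$ or $1$ is critical only if $\chi(0)$ or $\chi(1)$ lies in one of finitely many fixed hyperplanes.

\emph{Counting along a line.} Fix $i$ and put $w=a_i^ya_i^s$. Let $P\subset\R^{4p}$ be the box on which $D=(d^0,d^1)$ is uniform, and let $X(D)$ be the number of values critical for $i$. Let $\phi\in\R^{2p}$ have $i$-th pair $(a_i^y,-a_i^s)$ and all other pairs zero, and put $\psi=(\phi,\phi)$.

Fix $D\in P$. Replacing $D$ by $D+\alpha\psi$ does not change $g$, and it replaces $d(t)$ by $d(t)+\alpha\phi$. Let $\mathcal K$ consist of the triples $(t,\alpha,Z-\alpha\phi)$ such that $D+\alpha\psi\in P$, the vector $Z$ solves \eqref{slack} at $t$ for the data $D+\alpha\psi$, and $Z_i=(0,0)$. We check the hypotheses of Lemma~\ref{count} with $\Pi=3Q(a)/\theta$. Clearly $|Q(g)|\le Q(a)\le\Pi$.
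\begin{itemize}
\item[a)] For $W=Z-\alpha\phi$ we have $W-tg\in d^0+\cL$.
\item[b)] Pair $i$ contributes exactly $-w(\alpha-\alpha')^2$ to $Q(W-W')$. The other pairs contribute at most zero, by \eqref{anti}.
\item[c)] Both $D$ and $D+\alpha\psi$ lie in $P$, so $|\alpha|\le1$. By \eqref{l1}, $|[g,W]|\le[Z,a]+2w\le\Pi$.
\end{itemize}
We conclude that, for every $D\in P$,
\begin{equation}\label{line}
\int_{\{\alpha:\,D+\alpha\psi\in P\}}X(D+\alpha\psi)\,d\alpha\le V,\qquad V=3\sqrt{\frac{Q(a)}{\theta w}}.
\end{equation}

\emph{Averaging over lines.} The vector $\psi$ has four nonzero coordinates $l$. For each of them, let $P_l$ be the facet of $P$, orthogonal to that coordinate, through which $\psi$ points inward, and let $\Lambda_l$ be the side length of $P$ in that coordinate. Then $\operatorname{vol}(P_l)=\operatorname{vol}(P)/\Lambda_l$ and $|\psi_l|/\Lambda_l\le1/\theta$. Every point of $P$ has the form $D+\alpha\psi$ with $D$ in one of these four facets, and the map $(D,\alpha)\mapsto D+\alpha\psi$ on $P_l\times\R$ has Jacobian $|\psi_l|$. By \eqref{line},
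\[
\mathbb EX\le\frac1{\operatorname{vol}(P)}\sum_l|\psi_l|\operatorname{vol}(P_l)\,V\le\frac{4V}{\theta}.
\]
Summing over $i$ proves the theorem.
\end{proof}

\section{Results related to the analysis of \texttt{RC-ASA}}\label{appB}

\begin{proof}[Proof of Proposition~\ref{invariant}]
Clearly $\bar z^+\in\F$. Write $z-\ell=Z=(Y,S)$, so that $z-\bar z=Z-d\in\cL$, and define
\[
h_i=\frac{Y_i\bar s_i+S_i\bar y_i}{v_i}=v_i\Big(\frac{Y_i}{\bar y_i}+\frac{S_i}{\bar s_i}\Big)\ge0.
\]
From \eqref{dist}, \eqref{mono} and $Q(Z)=0$ we get
\begin{equation}\label{rh}
0.9\,r^\top h\le[Z,d]\le Q(d)\le\|r\|^2.
\end{equation}
With \eqref{inv}, this gives
\begin{equation}\label{hn}
\|h\|\le\|h\|_1\le\frac6\rho\,r^\top h\le20\sqrt p\,\|r\|\le60\,p\rho.
\end{equation}
The update reads
\[
\frac{\bar y_i^+}{\bar y_i}=1+\beta\Big(\frac{Y_i}{\bar y_i}-\xi_i\delta_i\Big),\qquad
\frac{\bar s_i^+}{\bar s_i}=1+\beta\Big(\frac{S_i}{\bar s_i}-\xi_i'\delta_i\Big).
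\]
Both ratios are at least $1-\beta\delta_i\ge0.99$. By \eqref{hn} and $v_i\ge\rho$, both are at most $1+\beta h_i/v_i\le1.1$. This proves the last claim, and $\bar z^+>0$.

The geometric mean of the two ratios is $v_i^+/v_i$. It lies between $1-\beta\delta_i$ and their arithmetic mean, so
\[
v_i-\beta r_i\le v_i^+\le v_i-0.9\,\beta r_i+\beta h_i/2.
\]
Since $r_i^+=v_i^+-\rho+\beta\rho/6$, the left inequality gives
\[
r_i^+\ge(1-\beta)r_i+\beta\rho/6\ge\rho/6\ge\rho^+/6.
\]
The right inequality gives $0\le r^+\le\tilde r+(\beta\rho/6)e$, where $\tilde r=(1-0.9\beta)r+\beta h/2$. By \eqref{rh}, \eqref{hn} and $\beta p=1/600$,
\[
\|\tilde r\|^2\le\Big((1-0.9\beta)^2+\frac{\beta}{0.9}+100\,p\beta^2\Big)\|r\|^2
\le\Big(1-0.68\,\beta+\frac{101}{600}\,\beta\Big)\|r\|^2\le\Big(1-\frac\beta2\Big)\|r\|^2.
\]
Hence $\|\tilde r\|\le(1-\beta/4)\|r\|$, and
\[
\|r^+\|\le\Big(3-\frac{3\beta}4+\frac\beta6\Big)\sqrt p\,\rho\le\Big(3-\frac\beta2\Big)\sqrt p\,\rho=3\sqrt p\,\rho^+.\qedhere
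\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Initialization.} By \eqref{start}, the initial values satisfy $v_i^2\in[1.5\rho_0^2,2.5\rho_0^2]$ for $i<p$ and $v_p^2=6(p-1)\rho_0^2$. So $v_i\ge7\rho_0/6$ for all $i$, and $\|r\|^2\le\|v\|^2\le9p\rho_0^2$. Thus \eqref{inv} holds for $(\bar z^0,\rho_0)$.

For the shift $\tilde\ell^{-1}$, the state $\cN=\emptyset$ has $0.9\,\bar y^0\le y\le\bar y^0$. Then $s_i\ge3.6\,G-G>\bar s_i^0/2$ for $i<p$, and $s_p\ge\bar s_p^0$. So this state is valid.

\emph{Accuracy.} By Proposition~\ref{invariant}, \eqref{inv} holds at every iteration that is reached. Therefore $\delta_i\in[1/7,1]$ and
\begin{equation}\label{gapk}
Q(\bar z^k)=\|r+\rho_ke\|^2\le16\,p\rho_k^2\le16\,GR\exp\Big(-\frac{k}{1800p}\Big).
\end{equation}
In particular, $Q(\bar z^K)\le\eps$.

\emph{Pivots.} We apply Theorem~\ref{onehom} to each call of $\HOM$, as follows.
\begin{itemize}
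\item[-] For $\HOM(\tilde\ell^{-1},\ell^0)$, take $k=0$ and $\hat z^0=\hat z^1=\bar z^0$.
\item[-] For $\HOM(\ell^k,\tilde\ell^k)$, condition on all draws made before $\ell^k$, and take $\hat z^0=\hat z^1=\bar z^k$.
\item[-] For $\HOM(\tilde\ell^k,\ell^{k+1})$, condition on all draws made before $\tilde\ell^k$. They determine $\bar z^k$ and $\bar z^{k+1}$. Take $\hat z^0=\bar z^k$ and $\hat z^1=\bar z^{k+1}$.
\end{itemize}
In each case the coordinates of $(d^0,d^1)$ are conditionally independent and uniform on intervals. Let $a=1.1\,\bar z^k$ and $\theta=1/100$. We have $0.99\,\bar z^k\le\bar z^{k+1}\le a$, $\delta_i\in[1/7,1]$ and $0.1\cdot0.99/7>1.1\,\theta$. So every interval arising from \eqref{dist} lies in $[\theta a_l,a_l]$ and has length at least $\theta a_l$. The same is true for $\bar z^0-\tilde\ell^{-1}$, which is uniform on $[0.05\,\bar y^0,0.1\,\bar y^0]\times[0.5\,\bar s^0,\bar s^0]$.

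By \eqref{gapk} and $v_i\ge\rho_k$, we have $Q(a)/(a_i^ya_i^s)\le16p$. Theorem~\ref{onehom} and Proposition~\ref{pivots} show, by induction on the calls, that each call ends in a valid state with probability one, after $O(p^{3/2})$ expected pivots. There are $2K$ calls.
\end{proof}

\section{Results related to the enhanced version and to exact solutions}\label{appC}

\begin{proof}[Proof of Theorem~\ref{enh}]
Let $\Omega=\sum_i\omega_i=\frac32GR$, so that $\Omega/\omega_i\le3p$ for all $i$. Every solution $(t,z)$ of the problem in Step~3 satisfies
\begin{equation}\label{band}
z>0,\qquad z/t\in\F,\qquad Q(z)\le10\,\Omega.
\end{equation}
This gives the claimed accuracy at $t=2^K$.

\emph{Initialization.} Let $s^0=My^0+q$. For $i<p$ we have $s_i^0\in[3G,9G]$, so $y_i^0s_i^0\in[1.5\,\omega_i,9\,\omega_i]$. Also $s_p^0\in[R/2,3R/4]$, so $y_p^0s_p^0\in[2\omega_p,6\omega_p]$. Hence the initial state is valid at $t=1$.

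\emph{Regularity.} By \eqref{mono} and \eqref{band}, $[z/t,\bar z^0]\le10\,\Omega+Q(\bar z^0)$. Since $\bar z^0>0$, the solutions form a bounded set.

Suppose that a solution has two pairs at corners. Then $p+2$ of its coordinates take values of the form $y_j=10^ky_j^0$ or $s_j=10^k\omega_j/y_j^0$, with integer exponents. The subspace $\{(t,z):s=My+tq\}$ has dimension $p+1$, so any $p+2$ coordinates satisfy a fixed nontrivial linear relation on it. Thus $y^0$ satisfies one of countably many fixed equations
\[
\sum_j\big(\gamma_jy_j^0+\gamma_j'/y_j^0\big)=0,\qquad(\gamma,\gamma')\ne0,
\]
each of which has probability zero. For a fixed $t$, the same argument with $p+1$ coordinates and an affine relation shows that $t$ is critical with probability zero. So the problem is regular with probability one.

\emph{Pivots.} Fix $\bar t\in\{1,2,4,\dots,2^{K-1}\}$, an index $i$ and $w\in\{\omega_i,10\,\omega_i\}$, and condition on all $y_j^0$ with $j\ne i$. Let $\mathcal K$ consist of the triples $(t/\bar t-1,\alpha,W)$ such that
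\[
t\in[\bar t,2\bar t\,],\qquad W/t\in\F,\qquad W_j\in\Gamma_j\ \ (j\ne i),\qquad W_i=\big(\exp\alpha,\ w\exp(-\alpha)\big).
\]
This set does not depend on $y_i^0$, and its vectors $W$ satisfy \eqref{band}. If it is empty there is nothing to count. Otherwise pick one member, with parameter $\hat t$ and vector $\hat W$, and put $g=\bar t\,\hat W/\hat t$. We check the hypotheses of Lemma~\ref{count} with $\Pi=25\,\Omega$. Clearly $0\le Q(g)\le10\,\Omega$.
\begin{itemize}
\item[a)] We have $W-(t/\bar t)g=t\,(W/t-\hat W/\hat t)\in\cL$.
\item[b)] Pair $i$ contributes $-4w\sinh^2((\alpha-\alpha')/2)\le-w(\alpha-\alpha')^2$ to $Q(W-W')$. The other pairs contribute at most zero, by \eqref{anti}.
\item[c)] By \eqref{mono} and $\hat t\ge\bar t$,
\[
0\le[g,W]=\bar t\,t\,\big[\hat W/\hat t,\,W/t\big]\le10\,\Omega\,\big(t/\bar t+\bar t/t\big)\le25\,\Omega.
\]
\end{itemize}
Hence $\int\nu\le\sqrt{75\,\Omega/w}$.

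The number of values $t\in[\bar t,2\bar t\,]$ at which some solution has $z_i$ at a corner with product $w$ is at most $\sum_{k\in\mathbb Z}\nu(\ln y_i^0+k\ln10)$. The variable $\ln y_i^0$ has density at most $2$ on an interval of length $\ln2$, and the translates of this interval by multiples of $\ln10$ are disjoint. So the expectation of this sum is at most $2\sqrt{75\,\Omega/w}$.

Summing over the two values of $w$ and over $i$, the expected number of critical values in $[\bar t,2\bar t\,]$ is at most
\[
p\cdot2\sqrt{225\,p}\,\big(1+10^{-1/2}\big)\le40\,p^{3/2}.
\]
There are $K$ such intervals, and Proposition~\ref{pivots} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
The polyhedron $\F_+=\{z\in\F:z\ge0\}$ is pointed and has dimension at most $p$. By Cramer's rule, there is a computable $\Delta=2^{O(L)}$ such that every nonzero coordinate of every vertex of $\F_+$ is at least $1/\Delta$. Take $\eps=\min\{GR,(2p\Delta)^{-2}\}$. Then $\log(16GR/\eps)=O(L)$, and the pivot bounds follow from Theorems~\ref{main} and~\ref{enh}.

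Let $z$ be the output. Select in each pair a coordinate that is smallest at $z$, and let $\varphi$ be the linear function that adds the selected coordinates. Then $\varphi\ge0$ on $\F_+$ and $\varphi(z)\le p\sqrt\eps<1/\Delta$. While the current point is not a vertex, move within its minimal face, without increasing $\varphi$, until a further coordinate vanishes. This is possible because $\F_+$ is pointed and $\varphi$ is bounded below on it. After at most $p$ ratio tests we reach a vertex with $\varphi<1/\Delta$. All its selected coordinates are zero, so it solves \eqref{lcp}. Part a) now follows from Proposition~\ref{gap}.

For b), consider the problem $u\ge0$, $Hu+c\ge0$, $u^\top(Hu+c)=0$, with $H$ monotone and encoding length $L_0$. Choose $R=2^{O(L_0)}$ larger than $e^\top u$ at every vertex of $\{u\ge0:Hu+c\ge0\}$, and solve \eqref{lcp} with the data \eqref{border}, for which $L=O(L_0)$. Let $z$ be the solution found, with $y=(u,\lambda)$. If $\lambda=0$, then $u$ solves the given problem.

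Conversely, suppose that the given problem is solvable. Its solution set is a union of faces, so some vertex $u^\star$ is a solution. Then $y^\star=(u^\star,0)$ gives a solution $z^\star$ of \eqref{lcp} with $s_p^\star>0$. By \eqref{mono}, $\lambda s_p^\star\le[z,z^\star]\le0$, so $\lambda=0$. Thus $\lambda>0$ shows that the given problem has no solution. Finally, the optimality conditions of a convex quadratic or linear program form a monotone linear complementarity problem \cite{CPS}.
\end{proof}

\end{document}
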